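\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\def\Aut{\operatorname{Aut}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Tors{\operatorname{Tors}}
\def\Av{\operatorname{Av}}
\def\gr{\operatorname{gr}}
\def\rk{\operatorname{rk}}
\def\sEnd{\mathcal{E}nd\,}
\def\sHom{\mathcal{H}om}
\def\cC{\mathcal{C}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\fA{\mathfrak{A}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fj{\mathfrak{j}}
\def\fn{\mathfrak{n}}
\def\fu{\mathfrak{u}}
\def\fv{\mathfrak{v}}
\def\Z{\mathbb{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}

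\title{An exact Weyl law for $p$-adic half-densities on the stack of vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Let $R$ be a complete discrete valuation ring with uniformizer $t$, fraction field $F$ and finite residue field $k$ of cardinality $q$. If $X$ is an Artin stack over $R$, its points over $R/t^n$ can be counted with weights coming from their automorphisms. Balwe (\cite{Ba}) showed that, for $p$-adic $F$, these counts lead to a measure on $\pi_0(X(R))$ and to rational Poincar\'e series, as they do for schemes (\cite{De}).

When $X$ is a smooth proper scheme, the number $|X(R/t^n)|$ is also a dimension. The functions on $X(R/t^n)$ form a subspace $H_n$ of the Hilbert space of half-densities on $X(F)$, and the union of these subspaces is dense. For a smooth stack, the corresponding problem is no longer one of counting points. A point over $F$ can have infinitely many integral models, and a function on $X(R/t^n)$ gives a half-density only after summing over all of them. It is not clear that this sum converges, and it can have a large kernel. The problem is to find the dimension of its image $H_n$.

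The case of greatest interest is the stack $X$ of vector bundles of rank $r$ and degree $d$ on a smooth projective curve $\cC$ over $R$ of genus $g\geq 2$. Here the Hilbert space is the one on which the Hecke operators of the analytic Langlands correspondence act (\cite{Ko}, \cite{EFK}, \cite{BK}), and the $H_n$ are the spaces of automorphic forms of level $n$. Each set $\pi_0(X(R/t^n))$ is infinite when $r\geq 2$. Let $D=1+r^2(g-1)$, and let $M(k)$ be the set of isomorphism classes of stable Higgs bundles of rank $r$ and degree $d$ on the special fibre. Our main result (Theorem \ref{main}) is that, if $r$ and $d$ are coprime, then
\begin{equation}
\label{weyl}
\dim H_n=q^{(n-2)D}\,|M(k)| \qquad\text{for every } n\geq 1\text{.}
\end{equation}
There is no restriction on $q$ or on the characteristic of $F$.

The right-hand side of (\ref{weyl}) is the symplectic volume of the set of Higgs bundles over $F$ obtained from the stable integral ones by multiplying the Higgs field by $t^{-n}$. Thus (\ref{weyl}) is a Weyl law with no error term. For $n=1$ it says that $\dim H_1$ is the number of geometrically indecomposable bundles on the special fibre. The formula comes from an orthogonal decomposition of $H_n$ into explicit pieces indexed by stable Higgs bundles (Theorem \ref{structure}). This decomposition also shows that the Schwartz space of the stack injects into the Hilbert space.

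The maps from functions on $X(R/t^n)$ to half-densities are due to Braverman and Kazhdan (\cite{BK}, see also \cite{BKPW}), who conjectured that Schwartz half-densities are square-integrable. Pointwise convergence in rank two is proved in \cite{BKP2}, and square-integrability for parabolic bundles of rank two on the projective line in \cite{KP}. Compactness of Hecke operators in rank two is the subject of \cite{Cp}. We need square-integrability in order to define $H_n$, so we include a proof. We know of no earlier formula for $\dim H_n$. The closest statements are the counts of unramified cusp forms over a finite field by Drinfeld (\cite{Dr}) and Yu (\cite{Yu}), in which $q^{-D}|M(k)|$ occurs together with correction terms.

Several ideas are borrowed. The decomposition of functions on $X(R/t^n)$ according to Higgs fields is the orbit method of \cite{BKP1}. The lattice chains, which allow us to treat $n=1$, come from the theory of minimal $K$-types (\cite{Bu}, \cite{MP}). The central argument carries out Langton's semistable reduction (\cite{La}, and \cite{Ni} for Higgs bundles) on functions instead of bundles. On functions this process does not stop, but we show that it enters a cycle on which it acts by a scalar smaller than $1$.

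We begin with an averaging lemma for torsors, and use the same counting to define $H_n$. We then expand functions along Higgs bundles and show that the stable terms are orthogonal. Finally, we remove the unstable terms and count what is left.

\begin{convention}
The following notation is fixed throughout.
\begin{itemize}
\item[(1)] The curve $\cC$ is smooth and projective over $R$, with geometrically connected fibres of genus $g\geq2$. Its special fibre is $C$, and $\omega$ is the canonical bundle of $C$. The stack $X$ is smooth over $R$ of relative dimension $D-1$. We do not assume that $r$ and $d$ are coprime unless we say so.
\item[(2)] Coherent sheaves on $\cC$ are identified with their $t$-adic completions, which are sheaves on the space $C$. Torsors are taken for the Zariski topology of $C$.
\item[(3)] For a coherent sheaf killed by a power of $t$, $\chi$ is the length of $H^0$ minus the length of $H^1$. For coherent sheaves on $C$ we put $\chi(A,B)=\dim\Hom(A,B)-\dim\Ext^1(A,B)$. This depends only on ranks and degrees, and
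\[
\chi(A,B)+\chi(B,A)=-2(g-1)\rk A\,\rk B\text{.}
\]
\item[(4)] We fix a non-trivial character $\psi$ of $k$, and write $\langle\ ,\ \rangle$ for the Serre duality pairing on $C$.
\end{itemize}
\end{convention}

\section{Counting torsors on a curve}

If $\mathcal G$ is a groupoid with finite automorphism groups and $\Phi$ is a function on $\pi_0(\mathcal G)$, we put
\[
\#(\mathcal G,\Phi)=\sum_{x\in\pi_0(\mathcal G)}\frac{\Phi(x)}{|\Aut x|}\text{,}\qquad \#\mathcal G=\#(\mathcal G,1)\text{.}
\]
Given a functor $\mathcal G\to\mathcal H$ of such groupoids, an absolutely convergent sum can be computed by counting first along the homotopy fibres and then over $\mathcal H$ (compare \cite{Ba}, Section 4). We will mostly use this for $\Tors(G)\to\Tors(G/G')$, where $G'$ is a normal subsheaf of a sheaf of groups $G$. The fibre through a torsor $P$ is the groupoid of torsors under the twist of $G'$ by $P$.

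\begin{lemma}
\label{mass}
Let $\fn$ be a coherent sheaf of nilpotent algebras without unit, killed by a power of $t$.
\begin{itemize}
\item[(1)] Twisting by a $(1+\fn)$-torsor does not change $\chi(L)$, for any coherent $\fn$-bimodule $L$ killed by a power of $t$.
\item[(2)] We have $\#\Tors(1+\fn)=q^{-\chi(\fn)}$.
\item[(3)] If $\fn'$ is an ideal of $\fn$ containing $\fn^2$, the counting measure on $\Tors(1+\fn)$ maps to a uniform measure on $H^1(\fn/\fn')$.
\end{itemize}
\end{lemma}

\begin{proof}
The group $1+\fn$ acts trivially, by conjugation, on the graded pieces of the filtration $\sum_{a+c=j}\fn^aL\fn^c$ of $L$. This proves (1).

Cover $C$ by two affine open sets. A class in $H^1(\fn/\fn')$ is given by a section over their intersection, and this section lifts to $1+\fn$. Thus $\Tors(1+\fn)\to\Tors(\fn/\fn')$ is essentially surjective, and its fibres are the groupoids of torsors under twists of $1+\fn'$. Taking $\fn'=\fn^2$ and using (1), we obtain (2) by induction on the order of nilpotence. For general $\fn'$, (1) and (2) show that all the fibres have the same cardinality, which is (3).
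\end{proof}

A \emph{lattice} in a vector bundle on $\cC_F$ is an extension of it to a vector bundle on $\cC$. Since $\cC$ is a regular surface, lattices exist and the intersection of two lattices is a lattice. So is the kernel of a surjection from a lattice to a vector bundle on $C$. An inclusion of lattices can be checked at the generic point of $C$.

Let $S_n$ be the space of finitely supported complex functions on $\pi_0(X(R/t^n))$, regarded as functions on $\pi_0(X(R))$. The $p$-adic measure $\mu$ is given by
\[
\int f\,d\mu=(1-q^{-1})\,q^{-n(D-1)}\,\#(X(R/t^n),f)\qquad (f\in S_n)\text{.}
\]
Up to a constant factor, this is the measure of \cite{Ba}.

\begin{definition}
A \textbf{configuration} is a finite tuple $x=(E,E',\ldots)$ of lattices in one vector bundle of rank $r$ and degree $d$ on $\cC_F$. We denote by $\fA_x$ the sheaf of endomorphisms preserving all these lattices. For a function $\Phi$ on isomorphism classes of configurations, we put
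\[
\int\Phi=\int_{X(R)}\sum_{E',\ldots}\Phi(E,E',\ldots)\,d\mu(E)\text{.}
\]
\end{definition}

The configurations which are locally isomorphic to $x$ are its twists $x^P$ by $\fA_x^\times$-torsors. Suppose all the lattices lie between $t^aE$ and $t^{-a}E$. For $N\geq2a$, the reduction of $x$ modulo $t^N$ is $E/t^NE$ together with the subsheaves $t^aE'/t^NE,\ldots$. We say that $\Phi$ has \emph{finite level} if it is supported on such configurations for some $a$, and depends only on the reduction modulo some $t^N$. Then $\int\Phi$ is a constant multiple of the count of $\Phi$ over the groupoid of reductions. Local isomorphisms modulo $t^N$ lift, so this groupoid is a disjoint union of groupoids $\Tors((\fA_x/t^N\sEnd E)^\times)$.

By an \emph{ideal} we will mean a rule, compatible with local isomorphisms, which attaches to $x$ a topologically nilpotent two-sided ideal $\fn$ of $\fA_x$ containing a power of $t$. We say that $\Phi$ is \emph{$\fn$-invariant} if it is unchanged by twisting with $(1+\fn)$-torsors. If $\Phi$ has finite level, we define $\Av_\fn\Phi(x)$ to be the mean of $\Phi(x^P)$ for the counting measure on $\Tors(1+\fn/t^N\sEnd E)$, where $N$ is large.

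\begin{lemma}
\label{average}
Let $\Phi$ be of finite level and let $\fn$ be an ideal.
\begin{itemize}
\item[(1)] The function $\Av_\fn\Phi$ is $\fn$-invariant. If $\Phi$ is integrable, then $\int\Av_\fn\Phi=\int\Phi$.
\item[(2)] Suppose $\Phi$ is $\fn'$-invariant, where $\fn^2\subset\fn'\subset\fn$. Then $\Phi(x^P)$ depends only on the class $\eta\in H^1(\fn/\fn')$ of the $(1+\fn)$-torsor $P$, and $\Av_\fn\Phi(x)$ is its mean over $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
The value $\Av_\fn\Phi(x)$ is the mean of $\Phi$ on the fibre through $x$ of
\[
\Tors((\fA_x/t^N\sEnd E)^\times)\to\Tors((\fA_x/\fn)^\times)\text{,}
\]
which gives (1). Two torsors with the same class $\eta$ differ by a torsor under a twist of $1+\fn'$. So (2) follows from Lemma \ref{mass}(3).
\end{proof}

In the situation of (2) we write $\Phi(x^\eta)$ for $\Phi(x^P)$. If $\fn/\fn'$ is a vector bundle on $C$, Serre duality gives a \emph{Fourier expansion}
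\[
\Phi(x^\eta)=\sum_{\varphi}\Phi_\varphi(x)\,\psi\langle\varphi,\eta\rangle\text{,}\qquad \varphi\in H^0((\fn/\fn')^\vee\otimes\omega)\text{.}
\]
The twisting does not change $\fn/\fn'$, and the classes of successive twists add. Hence $\Phi_\varphi(x^\eta)=\psi\langle\varphi,\eta\rangle\Phi_\varphi(x)$.

\section{Half-densities on the stack of bundles}

The stack $X$ is an increasing union of open substacks $[Z/GL_N]$, where $Z$ is a smooth open subscheme of a Quot scheme over $R$. The scalars act trivially on $Z$. Let $\cU$ be the set of isomorphism classes of geometrically stable bundles of rank $r$ and degree $d$ on $\cC_F$. It is an $F$-analytic manifold of dimension $D$. The stable locus of $Z(F)$ is a principal $PGL_N(F)$-bundle over an open subset of $\cU$, and its complement has measure zero. We write $L^2(\cU)$ for the Hilbert space of half-densities on $\cU$.

A lattice $E$ determines an $R$-lattice in the fibre of the canonical bundle of $X$ at $E_F$, namely the one given by $\det R\Gamma(\sEnd E)$. We denote by $\nu_E$ the absolute value of a generator. If $E_F$ is stable, this is the density on the tangent space $H^1(\sEnd E_F)$ of $\cU$ for which the image of $H^1(\sEnd E)$ has volume $|H^1(\sEnd E)_{\mathrm{tors}}|^{-1}$.

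The pull-back of $\mu$ to $Z(R)$ is the canonical measure of $Z(R)$ divided by the volume of $PGL_N(R)$. Integrating along the orbits of $PGL_N(F)$ therefore gives
\begin{equation}
\label{unfold}
\int_{X(R)}f\,d\mu=\int_\cU\sum_{[E]}f(E)\,\nu_E\text{,}
\end{equation}
where $[E]$ runs over the lattices in the given bundle, up to multiplication by powers of $t$.

\begin{lemma}
\label{jacobian}
Let $E'\subset E$ be lattices and let $V=E|_C$. Suppose $E/E'$ has a filtration whose graded pieces are sheaves on $C$ with direct sum $Q$. Then
\[
\nu_{E'}/\nu_E=q^{\chi(Q,V)-\chi(V,Q)}\text{.}
\]
This ratio is invariant under every ideal.
\end{lemma}

\begin{proof}
Let $\fj=\sHom(E,E')$. Comparing the determinants of cohomology of $\sEnd E$ and $\sEnd E'$ with that of $\fj$, we find
\[
\log_q(\nu_{E'}/\nu_E)=\chi(\sEnd E'/\fj)-\chi(\sEnd E/\fj)\text{.}
\]
This is invariant by Lemma \ref{mass}(1). The two quotients are $\mathcal{E}xt^1(E/E',E')$ and $\sHom(E,E/E')$. The second has Euler characteristic $\chi(V,Q)$. By duality for the divisor $C\subset\cC$, the first has Euler characteristic $\chi(Q,E'|_C)=\chi(Q,V)$.
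\end{proof}

For $f\in S_n$ we put
\[
\pi_!f=\sum_{[E]}f(E)\,\nu_E^{1/2}\text{.}
\]
By (\ref{unfold}), we have, subject to absolute convergence,
\begin{equation}
\label{inner}
(\pi_!f,\pi_!f')=\int_{X(R)}\sum_{[E']}f(E)\overline{f'(E')}\,(\nu_{E'}/\nu_E)^{1/2}\,d\mu(E)\text{.}
\end{equation}

\begin{proposition}
\label{convergence}
The integral (\ref{inner}) converges absolutely. In particular, the series $\pi_!f$ converges absolutely almost everywhere and lies in $L^2(\cU)$.
\end{proposition}

\begin{proof}
We may assume that $f$ and $f'$ are the characteristic functions of the conditions $E|_C\cong V$ and $E'|_C\cong V'$. Normalize $E'$ so that $E'\subset E$ and $E'\not\subset tE$. Let $Q=E/E'$, and let $a$ be minimal with $t^aQ=0$. Choose an identification $E|_C=V$. For $1\leq i\leq a$ we have $t^{i-1}Q/t^iQ=V/W_i$, where $W_i$ is the image of the lattice $E^{(i)}=E\cap t^{1-i}E'$. Thus
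\[
W_1\subset\cdots\subset W_a\subset V\text{,}\qquad 0<\rk W_i<r\text{.}
\]

\noindent
\textit{(Step 1) The $W_i$ belong to a finite set $\mathcal W$ depending only on $V$ and $V'$.} Let $\lambda_1\leq\cdots\leq\lambda_r$ be the elementary divisors of $E'$ in $E$ at the generic point of $C$. The rank $e$ of $W_i$ is the number of $\lambda_j$ which are smaller than $i$. Put $\sigma=\lambda_1+\cdots+\lambda_e$. In an adapted basis, one sees that $t^{-\sigma}\Lambda^eE'\subset\Lambda^eE^{(i)}$ and that the induced map $\Lambda^eV'\to\Lambda^eW_i$ is non-zero. Hence $\deg W_i$ is bounded below. As $k$ is finite, $V$ has only finitely many subsheaves of degree above a given bound.

\medskip\noindent
\textit{(Step 2) Counting the quotients $Q$.} Fix the sequence $W_\bullet$. Let $\mathcal Q$ be the groupoid of coherent sheaves $Q$ killed by $t^a$, with an isomorphism $Q/tQ\cong V/W_1$ such that the kernel of $V\to t^{i-1}Q/t^iQ$ is $W_i$ for all $i$. We claim that
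\[
\log_q\#\mathcal Q\leq-\sum_{i=1}^{a-1}\chi(V/W_i,V/W_{i+1})\text{.}
\]
(This is a variant of the count of nilpotent endomorphisms in \cite{Sc}.) The sheaf $Q_1=tQ$ is an object of the analogous groupoid for $W_2,\ldots,W_a$. Put $G=V/W_1$. The fibre over $Q_1$ consists of the extensions of $G$ by $Q_1$ for which multiplication by $t$ induces a prescribed map $G\to Q_1/tQ_1$.

Let $T$ be the kernel of $t$ on $Q_1$. An extension which induces the zero map comes from an extension of $G$ by $T$ on $C$. So the fibre has at most $|\Ext^1_C(G,T)|$ isomorphism classes, each with automorphism group $\Hom_C(G,T)$. The sheaf $T$ has the same rank and degree as $Q_1/tQ_1=V/W_2$. The claim follows by induction on $a$.

\medskip\noindent
\textit{(Step 3) Counting the surjections $E\to Q$.} Take $N>a$, and let $\mathcal E$ be the groupoid of lifts of $V$ to $\cC_{R/t^N}$. By Lemma \ref{mass}, $\log_q\#\mathcal E=-\chi(t\sEnd E/t^N\sEnd E)$. For $Q\in\mathcal Q$, consider the pairs $(E,s)$ where $E\in\mathcal E$ and $s:E\to Q$ lifts $V\to V/W_1$. Two such maps $s$ differ by a map $E\to tQ$, which lifts locally to $tE$. Hence all such pairs are locally isomorphic. Their sheaf of automorphisms is $1+\fn$, where $\fn$ is the kernel of the surjection
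\[
t\sEnd E/t^N\sEnd E\to\sHom(E,tQ)\text{.}
\]
By Lemma \ref{mass}, the groupoid of pairs is empty or has cardinality
\[
\#\mathcal E\cdot q^{\sum_{i\geq2}\chi(V,V/W_i)}\text{.}
\]
Together with Step 2, this shows that the mean over $E$ of the number of lattices $E'$ with invariants $W_\bullet$ is at most $q^{\sum_{i<a}\chi(W_i,V/W_{i+1})}$.

\medskip\noindent
\textit{(Step 4) Summation.} We have $W_i\neq W_{i+1}$ for at most $|\mathcal W|$ indices $i$. So the last exponent differs from $\sum_{i\leq a}\chi(W_i,V/W_i)$ by a bounded amount. By Lemma \ref{jacobian},
\[
\log_q(\nu_{E'}/\nu_E)^{1/2}=\frac12\sum_{i\leq a}\bigl(\chi(V/W_i,W_i)-\chi(W_i,V/W_i)\bigr)\text{.}
\]
Thus the contribution of $W_\bullet$ to (\ref{inner}) is at most a constant times
\[
q^{-(g-1)\sum_i\rk W_i\,(r-\rk W_i)}\leq q^{-a}\text{.}
\]
There are at most $(a+1)^{|\mathcal W|}$ sequences of length $a$, so the sum converges.
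\end{proof}

\begin{definition}
The space of half-densities of level $n$ is $H_n=\pi_!(S_n)\subset L^2(\cU)$.
\end{definition}

We recall the Schwartz space $\cS$ of half-densities on the stack $X_F$ (\cite{GK}, \cite{BK}). For a chart $[Z/GL_N]$, one takes the $GL_N(F)$-coinvariants of the compactly supported locally constant sections of $|\omega_X|^{1/2}\otimes|\omega_{Z/X}|$ on $Z(F)$. This does not depend on the presentation, and $\cS$ is the direct limit over the charts. On $Z(R)$ the line bundle has a canonical section, which we normalize by the volume of the group of integral points. Multiplication by this section gives a map $\iota:\bigcup_nS_n\to\cS$.

We say that a function $\Phi$ of finite level has compact support if, on its support, $E|_C$ lies in a finite set. In that case we define $\iota(\Phi)$ and $\pi_!\Phi$ by first summing over all the lattices except $E$.

\begin{lemma}
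\label{change}
\begin{itemize}
\item[(1)] The map $\iota$ is surjective. Integration along orbits defines a map $\cS\to L^2(\cU)$ with dense image, which sends $\iota(f)$ to $\pi_!f$.
\item[(2)] Let $\Phi(E,E')$ have finite level and compact support, and let
\[
\Phi^*(E',E)=\Phi(E,E')(\nu_E/\nu_{E'})^{1/2}\text{.}
\]
Then $\iota(\Phi)=\iota(\Phi^*)$.
\end{itemize}
\end{lemma}

\begin{proof}
Having a lattice in a given quasi-compact open substack of $X$ is an open condition on $Z(F)$, and every bundle has a lattice. So, after enlarging the chart, an element of $\cS$ is represented by a section supported on finitely many translates of $Z(R)$. We cut it into pieces, translate them into $Z(R)$ and average over $GL_N(R)$. This shows that $\iota$ is surjective. The same argument for the absolute value of the section, together with Proposition \ref{convergence}, shows that the orbital integrals converge almost everywhere and lie in $L^2(\cU)$. The image contains the compactly supported locally constant half-densities on $\cU$, which come from the stable locus. This proves (1).

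For (2), choose a chart containing all the lattices which occur. Then $\Phi$ pulls back to a compactly supported locally constant function on the set of pairs $(z,\gamma)\in Z(R)\times GL_N(F)$ with $\gamma z\in Z(R)$. Let $s_\gamma$ be the product of $\Phi(\cdot,\gamma)$ and the canonical section, and give $GL_N(R)$ volume $1$. The section $\int s_\gamma\,d\gamma$ represents $\iota(\Phi)$. Translation by $\gamma$ multiplies the canonical section by $(\nu_E/\nu_{E'})^{1/2}$, so $\int\gamma s_\gamma\,d\gamma$ represents $\iota(\Phi^*)$. Both integrals are finite sums, and they have the same class in the coinvariants.
\end{proof}

Thus any lattice of a configuration may be used as the first one, at the cost of the factor computed in Lemma \ref{jacobian}.

\section{Expanding functions along Higgs bundles}

In this section and the next, we fix integers $b,m\geq1$. The case $b=1$, $m=n-1$ is enough for proving (\ref{weyl}) when $n\geq2$.

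\begin{definition}
A \textbf{chain} is a sequence $E=(E_i)_{i\in\Z}$ of lattices with $E_{i+1}\subset E_i$ and $E_{i+b}=tE_i$. We regard it as the configuration $(E_0,\ldots,E_{b-1})$. We denote by $\fa_j=\fa_j(E)$ the sheaf of endomorphisms mapping $E_i$ into $E_{i+j}$ for all $i$.
\end{definition}

The quotients $V_i=E_i/E_{i+1}$ are vector bundles on $C$. Identifying $V_{i+b}$ with $V_i$ by means of $t$, we get a $\Z/b$-graded bundle $V=\gr E$ of rank $r$ and degree $d$. Locally a chain is a direct sum of chains of rank one, so
\[
\fa_j/\fa_{j+1}=\sHom^j(V,V):=\bigoplus_{i\in\Z/b}\sHom(V_i,V_{i+j})\text{.}
\]
Shifts of chains and of graded bundles are written $V(j)_i=V_{i+j}$.

A \emph{graded Higgs bundle} is a pair $h=(V,\varphi)$, where $V$ is a $\Z/b$-graded bundle and $\varphi$ is a section of $\sHom^{-m}(V,V)\otimes\omega$. Stability is defined by the slopes of graded $\varphi$-invariant subsheaves.

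There are only finitely many semistable $h$ of rank $r$ and degree $d$. Indeed, the Harder--Narasimhan filtration of $V$ is graded. If two consecutive slopes differ by more than $2g-2$, the corresponding step is $\varphi$-invariant and destabilizes $h$.

\begin{lemma}
\label{simple}
Suppose that $r$ and $d$ are coprime and that $h$ is semistable of rank $r$ and degree $d$. Then $h$ is stable, $\End(h)=k$, and $h(j)\cong h$ only if $b$ divides $j$.
\end{lemma}

\begin{proof}
Stability is clear. So $\End(h)$ is a finite field, and its degree over $k$ divides both $r$ and $d$. If $h(j)\cong h$, the ranks and degrees of the $V_i$ are invariant under translation by $j$. Hence the order of $j$ in $\Z/b$ divides both $r$ and $d$.
\end{proof}

Let $S$ be the space of compactly supported $\fa_{m+1}$-invariant functions on chains. For $b=1$ this is $S_{m+1}$. Since $\fa_m^2\subset\fa_{m+1}$, each $f\in S$ has a Fourier expansion $f(E)=\sum_\varphi f_\varphi(E)$, where $\varphi$ runs over the Higgs fields on $\gr E$. Let $S(h)$ consist of those $f$ for which $f_\varphi(E)=0$ unless $(\gr E,\varphi)\cong h$. Grouping the terms of the expansion, we obtain
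\[
S=\bigoplus_hS(h)\text{.}
\]
Each $S(h)$ is finite-dimensional, since there are finitely many torsors under $1+\fa_1/\fa_{m+1}$. By Lemma \ref{change}(2), we have $\iota(S(h(j)))=\iota(S(h))$ for all $j$.

When $r$ and $d$ are coprime, we fix a set $\Sigma$ of representatives for the stable graded Higgs bundles of rank $r$ and degree $d$, up to isomorphism and shift.

\begin{proposition}
\label{orthogonal}
Suppose that $r$ and $d$ are coprime. Let $h,h'\in\Sigma$, $f\in S(h)$ and $f'\in S(h')$. Then $(\pi_!f,\pi_!f')$ is zero if $h\neq h'$, and equals $\int f\overline{f'}$ if $h=h'$.
\end{proposition}

\begin{proof}
By (\ref{inner}), the inner product is the integral of
\[
\Phi(E,E')=f(E)\overline{f'(E')}\,(\nu_{E'_0}/\nu_{E_0})^{1/2}
\]
over pairs of chains, where $E'$ is taken up to powers of $t$. Let $j$ be the largest integer with $E'_i\subset E_{i+j}$ for all $i$, and normalize $E'$ so that $0\leq j<b$. With $V=\gr E$ and $V'=\gr E'$, the inclusion induces a non-zero map $u:V'\to V(j)$.

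Let $\fn$ be the sheaf of endomorphisms mapping $E_{i+j}$ into $E'_{i+m}$ for all $i$, and define $\fn'$ in the same way with $m+1$ in place of $m$. These are ideals, and
\[
\fn\subset\fa_m(E)\cap\fa_m(E')\text{,}\qquad \fn^2\subset\fn'\subset\fa_{m+1}(E)\cap\fa_{m+1}(E')\text{.}
\]
We have $\fn/\fn'=\sHom^m(V(j),V')$. A class $\eta\in H^1(\fn/\fn')$ twists $E$ by $u\eta$ and $E'$ by $\eta u$, and does not change $\nu_{E'_0}/\nu_{E_0}$. So it multiplies the term $f_\varphi(E)\overline{f'_{\varphi'}(E')}$ by
\[
\psi\bigl(\langle\varphi,u\eta\rangle-\langle\varphi',\eta u\rangle\bigr)=\psi\langle\varphi u-u\varphi',\eta\rangle\text{.}
\]
By Serre duality, the mean of this factor is zero unless $\varphi u=u\varphi'$.

In that case $u$ is a non-zero morphism $h'\to h(j)$ of stable objects with the same slope, hence an isomorphism. Then $h=h'$ by the choice of $\Sigma$, $j=0$ by Lemma \ref{simple}, and $E'=E$ by Nakayama's lemma. Thus $\Av_\fn\Phi$ vanishes except when $h=h'$ and $E'=E$. By Proposition \ref{convergence} we can split the integral according to the distance between $E_0$ and $E'_0$. On each part $\Phi$ has finite level, and Lemma \ref{average} gives the result.
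\end{proof}

\begin{proposition}
\label{dimension}
Suppose that $r$ and $d$ are coprime and that $h=(V,\varphi)$ is stable. Then
\[
\log_q\dim S(h)=\lceil m/b\rceil-1-\sum_{j=1}^{m-1}\chi(\sHom^j(V,V))\text{.}
\]
\end{proposition}

\begin{proof}
Lifting each $V_i$ to $\cC$, we get a chain with graded bundle $V$. Put $U_j=1+\fa_j$ for this chain. The chains $E$ with an identification $\gr E=V$ are its twists by $U_1$-torsors. The group $\Aut h=k^\times$ acts trivially on their isomorphism classes. So $f\mapsto f_\varphi$ identifies $S(h)$ with the space of functions on $\pi_0(\Tors(U_1/U_{m+1}))$ which transform by $\psi\langle\varphi,\cdot\rangle$ under $H^1(U_m/U_{m+1})$.

The orbits of this group are the classes $y\in\pi_0(\Tors(U_1/U_m))$. The stabilizer of a point over $y$ is the image of the homomorphism
\[
\partial:\Aut y\to H^1(U_m/U_{m+1})
\]
which measures the obstruction to lifting an automorphism. Thus $\dim S(h)$ is the number of $y$ for which the character $\gamma\mapsto\varepsilon(y,\gamma)=\psi\langle\varphi,\partial\gamma\rangle$ is trivial. In other words,
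\[
\dim S(h)=\#(\mathcal I,\varepsilon)\text{,}
\]
where $\mathcal I$ is the groupoid of pairs $(y,\gamma)$ with $\gamma\in\Aut y$.

Let $\Gamma$ be the image of $1+tR$ in $U_1/U_m$. It has order $q^{\lceil m/b\rceil-1}$. Scalars are unobstructed, so by Lemma \ref{mass} the pairs with $\gamma\in\Gamma$ contribute $|\Gamma|\,q^{-\chi(\fa_1/\fa_m)}$. This is the asserted value, and it remains to show that the other pairs contribute zero.

Suppose $\gamma\notin\Gamma$. Let $j<m$ be maximal such that, after multiplication by an element of $\Gamma$, $\gamma$ is a section of the twist of $U_j/U_m$. Its leading term $a\in H^0(\sHom^j(V,V))$ is neither zero nor a scalar. By Lemma \ref{simple}, $[a,\varphi]\neq0$.

The pairs which are locally isomorphic to $(y,\gamma)$ have the same $j$ and $a$. They are the torsors under the centralizer of $\gamma$, which contains the twist of $U_{m-j}/U_m$ as a normal subsheaf. Let us twist $(y,\gamma)$ by a torsor under this subsheaf, given by a cocycle $z$ on the intersection of two affine open sets. Let $\eta\in H^1(\sHom^{m-j}(V,V))$ be its class. The cocycle $\partial\gamma$ is multiplied by a commutator of lifts of $z$ and $\gamma$, which is $1\pm[\eta,a]$ modulo $\fa_{m+1}$. So $\varepsilon$ is multiplied by $\psi(\pm\langle[a,\varphi],\eta\rangle)$. This is a non-trivial character of $\eta$, and its mean is zero by Lemma \ref{mass}(3). Counting along these fibres completes the proof.
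\end{proof}

\section{Semistable reduction of half-densities}

We now show that the unstable $h$ contribute nothing new to $\iota(S)$. In this section $r$ and $d$ are arbitrary, except in Theorem \ref{structure}.

Let $E$ be a chain and let $W$ be a graded subbundle of $V=\gr E$. The preimages of the $W_i$ in the $E_i$ form a chain $E^W$, the \emph{modification} of $E$ along $W$. There is an exact sequence
\begin{equation}
\label{modification}
0\to(V/W)(1)\to\gr E^W\to W\to0\text{.}
\end{equation}

\begin{definition}
A \textbf{path} of length $\ell\geq1$ is a sequence of chains $(E^0,\ldots,E^\ell)$ such that $E^{s+1}$ is the modification of $E^s$ along a graded subbundle $W^s$ of $V^s=\gr E^s$. For $s\geq1$, we require $W^s$ to be a complement to the subbundle $(V^{s-1}/W^{s-1})(1)$ given by (\ref{modification}).
\end{definition}

All the $W^s$ are identified with $W=W^0$. If $K=V^0/W$, then $V^\ell$ is an extension of $W$ by $K(\ell)$.

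Paths have a simple local form. Lift a local homogeneous basis of $W$ to $E^\ell$, and let $A$ be the chain which it generates. Lift a homogeneous basis of $K$ to $E^0$, and let $B$ be the chain which it generates. By induction on $s$, we have $W^s=\gr A$ and
\[
E^s=A\oplus B(s)\text{.}
\]
We write $[\alpha,\beta;\gamma,\delta]$ for the sheaf of endomorphisms whose components $A\to A$, $B\to A$, $A\to B$ and $B\to B$ raise the filtration of $E^0$ by at least $\alpha$, $\beta$, $\gamma$ and $\delta$ respectively. Then
\[
\fa_j(E^s)=[j,\,j-s;\,j+s,\,j]\text{,}\qquad\fA=[0,0;\ell,0]\text{.}
\]
For $1\leq\ell\leq m+1$ we define two ideals on paths of length $\ell$:
\begin{align*}
\fu_\ell&=\fa_{m+1}(E^0)+\fa_{m+1}(E^\ell)=[m+1,\,m+1-\ell;\,m+1,\,m+1]\text{,}\\
\fv_\ell&=\fu_\ell+\bigl(\fa_m(E^0)\cap\fa_m(E^\ell)\bigr)=[m,\,m+1-\ell;\,m+1,\,m]\text{.}
\end{align*}
We have $\fv_\ell^2\subset\fu_\ell$ and $\fv_\ell/\fu_\ell=\sHom^m(W,W)\oplus\sHom^m(K,K)$. So a $\fu_\ell$-invariant function has a Fourier expansion indexed by pairs of Higgs fields, one on $W$ and one on $K$. For graded Higgs bundles $w$ and $\kappa$, let $P_\ell(w,\kappa)$ be the space of $\fu_\ell$-invariant functions on paths of length $\ell$ whose expansions involve only pairs isomorphic to $(w,\kappa)$. These functions have finite level and compact support.

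For a graded Higgs bundle $h$, let $\beta(h)$ be the pair consisting of the slope and the rank of its maximal destabilizing subobject. We order these pairs lexicographically. For fixed $r$ and $d$, only finitely many values lie below a given one.

Fix an unstable $h$, let $w$ be its maximal destabilizing subobject, and let $\kappa=h/w$. For elements of $\cS$, we write $\equiv$ for congruence modulo
\[
\sum_{\beta(h')<\beta(h)}\iota(S(h'))\text{.}
\]
Lemmas \ref{step} and \ref{cycle} use only that $w$ is semistable and that every non-zero subobject of $\kappa$ has smaller slope. So they also hold with $\kappa$ replaced by any of its shifts.

\begin{lemma}
\label{start}
We have $\iota(S(h))\subset\iota(P_1(w,\kappa))$.
\end{lemma}

\begin{proof}
Given $f\in S(h)$, let $\Phi(E,E^W)$ be the sum of the $f_\varphi(E)$ over those $\varphi$ for which the maximal destabilizing subobject of $(\gr E,\varphi)$ is $W$. Summing over $W$ gives back $f$.

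The ideal $\fv_1$ is contained in $\fa_m(E)$. Its image in $\sHom^m(V,V)$ consists of the maps which preserve $W$, and the image of $\fu_1$ consists of those which also induce zero on $W$ and $K$. Since $\varphi$ preserves $W$, its pairing with a class coming from $\fv_1$ is the sum of the pairings on $W$ and on $K$. Hence $\Phi\in P_1(w,\kappa)$.
\end{proof}

Let $\ell\leq m$ and $\Phi\in P_\ell(w,\kappa)$. We regard $\Phi$ as a function on paths of length $\ell+1$ by forgetting the last chain, and put $\Phi^+=\Av_{\fu_{\ell+1}}\Phi$.

\begin{lemma}
\label{step}
We have $\Phi^+\in P_{\ell+1}(w,\kappa)$ and $\iota(\Phi)\equiv\iota(\Phi^+)$.
\end{lemma}

\begin{proof}
As $\ell\leq m$, the sheaf $\fb=\fa_m(E^\ell)=[m,m-\ell;m+\ell,m]$ is an ideal on paths $x$ of length $\ell$. Also $\Phi$ is $\fa_{m+1}(E^\ell)$-invariant. So we have an expansion $\Phi(x)=\sum_\varphi\Phi_\varphi(x)$ indexed by the Higgs fields on $V^\ell$.

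The image of $\fb\cap\fu_\ell$ in $\sHom^m(V^\ell,V^\ell)$ is $\sHom^m(W,K(\ell))$. By Serre duality, $\Phi_\varphi(x)=0$ unless $\varphi$ preserves $K(\ell)$. Moreover, $\fb\cap\fv_\ell$ maps onto $\fv_\ell/\fu_\ell$. It follows that, for each $\varphi$ which occurs, $h'=(V^\ell,\varphi)$ is an extension
\begin{equation}
\label{extension}
0\to\kappa(\ell)\to h'\to w\to0\text{.}
\end{equation}

A subobject of $h'$ has slope at most that of $w$, and in case of equality it embeds into $w$. If it also has the rank of $w$, it splits (\ref{extension}). Thus $\beta(h')<\beta(h)$ when (\ref{extension}) is not split. When it is split, the splitting is unique, because $\Hom(w,\kappa(\ell))=0$.

The paths $x^+$ of length $\ell+1$ which extend $x$ correspond to the complements $W^\ell$ of $K(\ell)$ in $V^\ell$. On such a path we have
\[
\fu_{\ell+1}^2\subset\fu_\ell\text{,}\qquad\fu_{\ell+1}=\fu_\ell+(\fu_{\ell+1}\cap\fb)\text{,}\qquad\fu_{\ell+1}/\fu_\ell=\sHom^m(K(\ell),W^\ell)\text{.}
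\]
By Lemma \ref{average}(2), averaging over $\fu_{\ell+1}$ keeps exactly the terms for which the component $W^\ell\to K(\ell)\otimes\omega$ of $\varphi$ vanishes. That is,
\[
\Phi^+(x^+)=\sum_{\varphi\text{ preserving }W^\ell}\Phi_\varphi(x)\text{.}
\]
Since $\fv_{\ell+1}=\fu_{\ell+1}+(\fv_\ell\cap\fb)$, this formula shows that $\Phi^+\in P_{\ell+1}(w,\kappa)$. By the uniqueness of the splitting, it also shows that
\[
\Psi(x):=\Phi(x)-\sum_{x^+}\Phi^+(x^+)
\]
is the sum of the $\Phi_\varphi(x)$ over those $\varphi$ for which (\ref{extension}) is not split.

We compute $\iota(\Psi)$ by Lemma \ref{change}(2), using the last chain $E^\ell$. By Lemma \ref{jacobian}, the factor which appears is a constant. Twisting $E^\ell$ by a $(1+\fb)$-torsor carries along all the paths which end at $E^\ell$, and does not change $V^\ell$ or its subbundle $K(\ell)$. So the sum of $\Psi$ over these paths is an element of $S$ whose expansion involves only non-split extensions $h'$. Hence $\iota(\Psi)\equiv0$.
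\end{proof}

These two lemmas take us to paths of length $m+1$. From there on, the process repeats itself.

\begin{lemma}
\label{cycle}
For $\Phi\in P_{m+1}(w,\kappa)$, we have $\iota(\Phi)\equiv0$.
\end{lemma}

\begin{proof}
To a path $x$ of length $m+1$ we attach the periodic systems of sheaves
\[
\overline A=(E^{m+1}_i/E^0_{i+m+1})_i\text{,}\qquad\overline B=(E^0_i/E^{m+1}_i)_i\text{,}
\]
with their transition maps. Locally they are $A/A(m+1)$ and $B/B(m+1)$. Here $\fA=[0,0;m+1,0]$ and $\fu_{m+1}=[m+1,0;m+1,m+1]$, so $\fA/\fu_{m+1}$ is the sheaf of endomorphisms of the pair $(\overline A,\overline B)$. Hence $\Phi(x)=\theta(\overline A,\overline B)$ for some function $\theta$ on isomorphism classes of such pairs. Define
\[
\Phi'(x)=\theta(\overline A,\overline B(-1))\text{,}\qquad\Phi^\flat(E^1,\ldots,E^{m+1})=\sum_{E^0}\Phi(E^0,\ldots,E^{m+1})\text{.}
\]

Clearly $\Phi'\in P_{m+1}(w,\kappa(1))$. The ideals $\fu_m$ and $\fv_m$ of the path $(E^1,\ldots,E^{m+1})$ are, in the notation for $x$,
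\[
[m+1,0;m+2,m+1]\subset\fu_{m+1}\qquad\text{and}\qquad[m,0;m+2,m]\subset\fv_{m+1}\text{.}
\]
This holds for every choice of $E^0$, so $\Phi^\flat\in P_m(w,\kappa(1))$.

Let us compute $(\Phi^\flat)^+$ on a path $y=(E^1,\ldots,E^{m+2})$. The possible chains $E^0$ correspond to the complements of $W^1$ in $V^1$. Let $c(y)$ be their number. For each of them, $(E^0,\ldots,E^{m+2})$ is a path. Its local form shows that the inclusions between the lattices identify the pair attached to $y$ with $(\overline A,\overline B(1))$, where $(\overline A,\overline B)$ is attached to $(E^0,\ldots,E^{m+1})$. Thus
\[
\Phi^\flat(E^1,\ldots,E^{m+1})=c(y)\,\Phi'(y)\text{.}
\]

Put $L=\sHom^0(K(1),W)$. The number $c(y)$ is $|H^0(L)|$ if the class of the extension $V^1$ in $H^1(L)$ is zero, and is zero otherwise. Twisting $y$ by a $(1+\fu_{m+1})$-torsor leaves $\Phi'(y)$ unchanged, and translates this class by the image of the torsor in $H^1(\fu_{m+1}/\fu_m)=H^1(L)$. By Lemma \ref{mass}(3), the mean of $c$ is $q^{\chi(L)}$. Therefore
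\[
(\Phi^\flat)^+=q^{\chi(L)}\,\Phi'\text{.}
\]

Now $E^0_0/E^1_0$ is the component $K_0$ of $K$ in degree zero. By Lemmas \ref{change}(2), \ref{jacobian} and \ref{step},
\[
\iota(\Phi)=q^{(\chi(V,K_0)-\chi(K_0,V))/2}\,\iota(\Phi^\flat)\equiv q^{(\chi(V,K_0)-\chi(K_0,V))/2+\chi(L)}\,\iota(\Phi')\text{,}
\]
where $V$ is any bundle of rank $r$ and degree $d$. We repeat this $b$ times. Since $\overline B(b)\cong\overline B$, we return to $\Phi$. The exponents add up to
\[
\frac{\chi(W,K)-\chi(K,W)}2+\chi(K,W)=-(g-1)\rk W\,\rk K\text{,}
\]
where the gradings are now forgotten. Thus
\[
\iota(\Phi)\equiv q^{-(g-1)\rk W\,\rk K}\,\iota(\Phi)\text{.}
\]
The scalar is smaller than $1$, so $\iota(\Phi)\equiv0$.
\end{proof}

\begin{theorem}
\label{structure}
For all $r$ and $d$, the space $\iota(S)$ is the sum of the $\iota(S(h))$ with $h$ semistable. In particular it is finite-dimensional. If $r$ and $d$ are coprime, the maps
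\[
\bigoplus_{h\in\Sigma}S(h)\longrightarrow\iota(S)\longrightarrow\pi_!(S)
\]
are bijective, and their composite is an isometry from the orthogonal direct sum.
\end{theorem}

\begin{proof}
By Lemmas \ref{start}, \ref{step} and \ref{cycle}, if $h$ is unstable then $\iota(S(h))$ lies in the sum of the $\iota(S(h'))$ with $\beta(h')<\beta(h)$. The first assertion follows by induction on $\beta(h)$. In the coprime case, it shows that both maps are surjective, since $\iota(S(h))$ is unchanged by shifts. The composite is an isometry by Proposition \ref{orthogonal}, so both maps are injective.
\end{proof}

\section{The Poincar\'e series}

A \emph{system of Hodge bundles} on $C$ is a $\Z$-graded vector bundle with maps $V_i\to V_{i-1}\otimes\omega$. Let $N_{r,d}$ be the number of stable systems of rank $r$ and degree $d$, up to isomorphism and translation of the grading.

\begin{theorem}
\label{main}
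The spaces $H_1\subset H_2\subset\cdots$ are finite-dimensional and their union is dense in $L^2(\cU)$. Suppose that $r$ and $d$ are coprime. Then the map $\cS\to L^2(\cU)$ is injective with image $\bigcup_nH_n$, and for every $n\geq1$
\[
\dim H_n=q^{(n-1)D}\,N_{r,d}=q^{(n-2)D}\,|M(k)|\text{.}
\]
\end{theorem}

\begin{proof}
First take $b=1$ and $m=n-1$ with $n\geq2$, so that $S=S_n$. Theorem \ref{structure} and Lemma \ref{change}(1) give all the assertions except the dimension formula. In the coprime case $\Sigma=M(k)$. We have $\chi(\sEnd V)=1-D$, so Proposition \ref{dimension} gives $\dim S(h)=q^{(n-2)D}$ for every $h\in\Sigma$. Thus
\begin{equation}
\label{first-count}
\dim H_n=q^{(n-2)D}\,|M(k)|\qquad(n\geq2)\text{.}
\end{equation}

Now let $n\geq1$, and take $b=r+1$ and $m=(n-1)b+1$. We claim that $\pi_!(S)=H_n$. For the chain $E_i=t^{\lceil i/b\rceil}E_0$, we have $\fa_{m+1}=t^n\sEnd E_0$. So a function in $S_n$ can be regarded as an element of $S$ supported on such chains, and $H_n\subset\pi_!(S)$.

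Conversely, let $h$ be stable. Its Higgs field has degree $-1$ in $\Z/b$. Since $h$ is indecomposable and $r<b$, the indices $i$ with $V_i\neq0$ form a proper interval of $\Z/b$. Hence $\Sigma$ can be identified with the set of stable systems of Hodge bundles up to translation, and we may assume that the interval is $\{0,\ldots,e\}$ with $e\leq b-2$. If $\gr E\cong V$, then $E_i=tE_0$ for $e<i\leq b$. For $0\leq i\leq e$ we have $i+m+1\leq nb$. These two facts give $t^n\sEnd E_0\subset\fa_{m+1}$. So summing a function in $S(h)$ over the chains with given $E_0$ produces an element of $S_n$. By Theorem \ref{structure}, $\pi_!(S)\subset H_n$, which proves the claim.

For these $b$ and $m$, we have $\lceil m/b\rceil=n$ and
\[
\sum_{j=1}^{m-1}\chi(\sHom^j(V,V))=(n-1)\chi(\sEnd V)=(n-1)(1-D)\text{.}
\]
Thus $\dim S(h)=q^{(n-1)D}$ for every $h\in\Sigma$, and $\dim H_n=q^{(n-1)D}N_{r,d}$. Comparing this with (\ref{first-count}) for $n=2$, we get $|M(k)|=q^DN_{r,d}$. This gives the remaining equality for $n=1$.
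\end{proof}

The identity $|M(k)|=q^DN_{r,d}$, which the proof yields as a by-product, is the one given by the Bia\l ynicki-Birula decomposition of the moduli space of Higgs bundles. For $n=1$ each $S(h)$ is a line, so $H_1$ has an orthogonal basis indexed by the stable systems of Hodge bundles.

Let $A_{r,d}(C)$ be the number of geometrically indecomposable vector bundles of rank $r$ and degree $d$ on $C$. For coprime $r$ and $d$, it is known that $|M(k)|=q^DA_{r,d}(C)$ (\cite{Sc} in large characteristic, \cite{MS} in general). Moreover, $A_{r,d}(C)$ is a universal Laurent polynomial in $q$ and the Frobenius eigenvalues of $C$, depending only on $g$ and $r$ (\cite{Sc}, \cite{Me}). This gives the following uniform rationality statement.

\begin{corollary}
If $r$ and $d$ are coprime, then
\[
\sum_{n\geq1}(\dim H_n)\,T^n=\frac{A_{r,d}(C)\,T}{1-q^DT}\text{.}
\]
In particular, this series depends only on $r$ and on the zeta function of $C$. It does not depend on $d$, on the lifting $\cC$, or on the characteristic of $F$.
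\end{corollary}

\begin{remark}
The Hecke operators attached to points of $\cC(R)$ act on the functions on $X(R/t^n)$, compatibly with the map to half-densities (\cite{BK}, \cite{BKPW}). Their degree-preserving products generate a commutative algebra which preserves each $H_n$ and is closed under adjoints. Thus $H_n$ has an orthonormal basis of joint eigenfunctions, and Theorem \ref{main} gives the exact number of eigenfunctions of level at most $n$. These facts about Hecke operators are not used in the proofs.
\end{remark}

\begin{remark}
When $r$ and $d$ are not coprime, Theorem \ref{structure} gives a finite spanning set for $H_n$ but not a basis, because Proposition \ref{orthogonal} needs stability. We have not determined $\dim H_n$ in that case. We have also not treated curves with bad reduction, or groups other than $GL_r$.
\end{remark}

\begin{thebibliography}{BKPW}

\bibitem[Ba]{Ba} C. Balwe, \textit{$p$-adic and motivic measure on Artin $n$-stacks}, Canad. J. Math. 67 (2015).

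\bibitem[BK]{BK} A. Braverman, D. Kazhdan, \textit{Automorphic functions on moduli spaces of bundles on curves over local fields: a survey}, Proc. ICM 2022; arXiv:2112.08139.

\bibitem[BKP1]{BKP1} A. Braverman, D. Kazhdan, A. Polishchuk, \textit{Automorphic functions for nilpotent extensions of curves over finite fields}, arXiv:2303.16259.

\bibitem[BKP2]{BKP2} A. Braverman, D. Kazhdan, A. Polishchuk, \textit{Schwartz $\kappa$-densities for the moduli stack of rank $2$ bundles on a curve over a local field}, arXiv:2401.01037.

\bibitem[BKPW]{BKPW} A. Braverman, D. Kazhdan, A. Polishchuk, K. F. Wong, \textit{Hecke operators for curves over non-archimedean local fields and related finite rings}, arXiv:2305.09595.

\bibitem[Bu]{Bu} C. J. Bushnell, \textit{Hereditary orders, Gauss sums and supercuspidal representations of $GL_N$}, J. Reine Angew. Math. 375/376 (1987).

\bibitem[Cp]{Cp} \textit{Compactness of Hecke operators for $PGL_2$-bundles over local fields}, preprint, arXiv:2612.36478.

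\bibitem[De]{De} J. Denef, \textit{The rationality of the Poincar\'e series associated to the $p$-adic points on a variety}, Invent. Math. 77 (1984).

\bibitem[Dr]{Dr} V. Drinfeld, \textit{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. 15 (1981).

\bibitem[EFK]{EFK} P. Etingof, E. Frenkel, D. Kazhdan, \textit{Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. 172 (2023).

\bibitem[GK]{GK} D. Gaitsgory, D. Kazhdan, \textit{Algebraic groups over a 2-dimensional local field: some further constructions}, in Studies in Lie Theory, Birkh\"auser, 2006.

\bibitem[KP]{KP} D. Kazhdan, A. Polishchuk, \textit{$L^2$-property for algebraic stacks over local non-archimedean fields}, arXiv:2601.14557.

\bibitem[Ko]{Ko} M. Kontsevich, \textit{Notes on motives in finite characteristic}, in Algebra, Arithmetic, and Geometry, Vol. II, Birkh\"auser, 2009.

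\bibitem[La]{La} S. G. Langton, \textit{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem[Me]{Me} A. Mellit, \textit{Poincar\'e polynomials of moduli spaces of Higgs bundles and character varieties (no punctures)}, Invent. Math. 221 (2020).

\bibitem[MP]{MP} A. Moy, G. Prasad, \textit{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. 116 (1994).

\bibitem[MS]{MS} S. Mozgovoy, O. Schiffmann, \textit{Counting Higgs bundles and type $A$ quiver bundles}, Compos. Math. 156 (2020).

\bibitem[Ni]{Ni} N. Nitsure, \textit{Moduli space of semistable pairs on a curve}, Proc. London Math. Soc. 62 (1991).

\bibitem[Sc]{Sc} O. Schiffmann, \textit{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. 183 (2016).

\bibitem[Yu]{Yu} H. Yu, \textit{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. 197 (2023).

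\end{thebibliography}

\end{document}
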